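\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\BC}{{\mathbb C}} \nc{\BV}{{\mathbb V}} \nc{\BZ}{{\mathbb Z}} \nc{\BG}{{\mathbb G}}
\nc{\CA}{{\mathcal A}} \nc{\CE}{{\mathcal E}} \nc{\CF}{{\mathcal F}} \nc{\CG}{{\mathcal G}}
\nc{\CK}{{\mathcal K}} \nc{\CL}{{\mathcal L}} \nc{\CM}{{\mathcal M}} \nc{\CN}{{\mathcal N}}
\nc{\CO}{{\mathcal O}} \nc{\CP}{{\mathcal P}} \nc{\CQ}{{\mathcal Q}} \nc{\CV}{{\mathcal V}}
\nc{\CZ}{{\mathcal Z}}
\nc{\bC}{{\mathbf C}} \nc{\bH}{{\mathbf H}} \nc{\bM}{{\mathbf M}}
\nc{\fg}{{\mathfrak g}} \nc{\fh}{{\mathfrak h}} \nc{\fm}{{\mathfrak m}}
\nc{\fn}{{\mathfrak n}} \nc{\fZ}{{\mathfrak Z}}
\nc{\hg}{{\widehat{\mathfrak g}}} \nc{\cg}{{\check{\mathfrak g}}} \nc{\cG}{{\check G}}
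\nc{\crit}{{\on{crit}}} \nc{\qc}{{\on{qc}}}
\nc{\Hom}{\on{Hom}} \nc{\RHom}{\on{RHom}} \nc{\Ext}{\on{Ext}} \nc{\End}{\on{End}}
\nc{\Rep}{\on{Rep}} \nc{\Gr}{\on{Gr}} \nc{\Ind}{\on{Ind}} \nc{\ind}{\on{ind}}
\nc{\Pair}{\on{Pair}} \nc{\vac}{\on{vac}} \nc{\act}{\on{act}} \nc{\ct}{\on{ct}}
\nc{\DR}{\on{DR}} \nc{\D}{\on{D}} \nc{\QCoh}{\on{QCoh}} \nc{\Lie}{\on{Lie}}
\nc{\Spec}{\on{Spec}}
\nc{\uV}{{\underline V}} \nc{\uz}{{\underline z}}
\nc{\ppart}{(\!(t)\!)} \nc{\pparz}{(\!(z)\!)}

\begin{document}

\title[Fusion and convolution with wild ramification]
{Fusion and convolution with wild ramification:\\
the Hecke eigen-property at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

This paper has two purposes. Frenkel and Gaitsgory \cite{FG1} proved that Iwahori-integrable Kac-Moody modules at the critical level are eigen-objects for the central sheaves. We first extend this theorem to modules that satisfy no integrability condition, and whose opers may have irregular singularities. We then deduce that the local system underlying an oper can be read off from the action of the loop group on the corresponding category of modules.

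\ssec{}
Let $G$ be a simple adjoint group over $\BC$, and $\cG$ its Langlands dual. By the theorem of Feigin and Frenkel \cite{FF,Fr}, a character $\chi$ of the center $\fZ$ of $\hg_\crit$ is a $\cg$-oper on the punctured disc. Let $\sigma_\chi$ be the underlying $\cG$-local system. It was proposed in \cite{FG2} that the modules with central character $\chi$ form the $G\ppart$-category with Langlands parameter $\sigma_\chi$.

The main theorem of \cite{FG1} (Theorem 5.4 there) supports this proposal when $\sigma_\chi$ has a regular singularity and unipotent monodromy. For an Iwahori-integrable module $\CM$ and $V\in\Rep(\cG)$, it gives an isomorphism
\begin{equation}\label{FG formula}
\CZ_V\star\CM\simeq\CV\otimes_\fZ\CM .
\end{equation}
Here $\CZ_V$ is the central sheaf of \cite{Ga}, obtained by letting a Satake sheaf approach the origin. The fiber of $\CV$ at $\chi$ is the fiber at the origin of Deligne's extension of the connection attached to $\sigma_\chi$ and $V$. The monodromy operators on the two sides correspond.

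\ssec{}
Much more is now known for regular singularities. The spherical category was identified with a category of sheaves on monodromy-free opers, compatibly with factorization and Hecke functors, in \cite{GLC2}. Nam \cite{Na} obtained the Iwahori version, compatibly with the whole affine Hecke category. This is the strongest result we know in the direction of \eqref{FG formula}. Monodromic central sheaves are studied in \cite{Sa,DT}, and a tamely ramified global spectral action is constructed in \cite{Fa}.

For arbitrary ramification, Raskin \cite{Ra2} described the Whittaker model of the category of modules in terms of opers. Bogdanova \cite{Bo} and Chen, Fu, Gaitsgory and Yang \cite{CFGY} showed that factorization module categories remember, respectively, sheaves of categories over local systems with restricted variation and actions of $G\ppart$. To our knowledge, however, no analogue of \eqref{FG formula} has been proved for irregular opers.

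\ssec{}
A general module has no level structure for which a central sheaf is available. Therefore we take nearby cycles \emph{after} combining the Satake sheaf with the module. For any category with an action of $G\ppart$ at the critical level, and objects $\CM,\CN$ in it, we define a complex $\Pair_V(\CM,\CN)$. It plays the role of the complex of maps from these nearby cycles to $\CN$. Its definition involves only the action of $G\ppart$, and it is acted on by the differential Galois group $\Pi$ of $\BC\pparz$.

Let $\Psi_\chi(V)$ be the space of formal solutions of the connection attached to $\sigma_\chi$ and $V$. Our main result, Theorem \ref{main}, gives for \emph{every} oper $\chi$, every module $\CM$ with central character $\chi$, and every bounded below $\CN$, an isomorphism
\begin{equation}\label{main formula}
\Pair_V(\CM,\CN)\simeq\RHom\bigl(\Psi_\chi(V)\otimes\CM,\CN\bigr).
\end{equation}
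It is $\Pi$-equivariant and compatible with tensor products. In particular, all irreducible modules are eigen-objects. The theorem also allows $\chi$ to vary in families, and covers the category $\CO$ with arbitrary complex weights. Theorem \ref{general} computes pairings out of compact modules with no condition on the center at all.

\ssec{}
We give two applications. The first returns to convolution. For a class of pairs $(J,\psi)$, where $J\subset G[[t]]$ is a subgroup and $\psi$ a character sheaf on it, we show that $\Pair_V(\CM,-)$ is represented by convolution with a D-module of irregular nearby cycles. This yields a literal analogue of \eqref{FG formula} (Corollary \ref{conv cor}). The class contains the Iwahori subgroup with any character, its radical with an affine generic character, and pairs of arbitrarily large depth. The Iwahori subgroup with the trivial character gives back \eqref{FG formula}.

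For the second, let $\bM_\chi$ be the full subcategory of the DG category of modules generated by those with central character $\chi$. We prove (Corollary \ref{orth}) that
\begin{quote}
\emph{if $\sigma_{\chi_1}\not\simeq\sigma_{\chi_2}$, then every $G\ppart$-equivariant functor $\bM_{\chi_1}\to\bM_{\chi_2}$ is zero.}
\end{quote}
Thus $\bM_\chi$ determines $\sigma_\chi$ itself, and not merely its semi-simplification. The opposite implication predicted by \cite{FG2}, that isomorphic local systems give equivalent categories, is not addressed here.

\ssec{}
The plan of the proof is that of \cite{FG1}: one relates geometry to chiral pairings, and computes the latter by the theorem of Beilinson and Drinfeld \cite{BD} on the vacuum module. Two points are different. In place of the duality argument of \cite{FG1}, which needs equivariant sheaves, we use the fact that inserting the vacuum preserves compactness. In place of Deligne's lattice, we use a continuous Poincar\'e lemma for the ring of formal solutions.

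The family of categories in Sect.~\ref{family} is a variant of the construction in \cite{CFGY}, which goes back to Beilinson and to \cite{Ga}. Our way of taking nearby cycles is due to Beilinson \cite{Be} and, in the irregular case, to Deligne \cite{De}. The last step in Sect.~\ref{sect rigid} is modeled on an idea of Drinfeld, see \cite{LZ}.

\ssec{}
Part I contains the main theorem. We construct its spectral side in Sect.~\ref{sect opers}, define the pairings and state the theorem in Sect.~\ref{sect fusion}, pass to chiral pairings in Sect.~\ref{sect chiral}, and finish the proof in Sect.~\ref{sect proof}. Part II contains the two applications. The appendix, Sect.~\ref{app}, proves the facts about families of connections that we need.

\vspace*{8mm}
\centerline{\bf\large Part I: The eigen-property}

\section{Formal solutions of opers}\label{sect opers}

\ssec{Recollections}\label{recol}
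DG categories are cocomplete, and functors between them are continuous. Representations of $\cG$ are finite-dimensional. Let $X$ be the affine line with coordinate $t$, and $U=X-0$. We trivialize $\omega_X$ and its square root by means of $dt$. The coordinate of a moving point is denoted by $z$. Let $T\subset G$ be a maximal torus, $\fh$ its Lie algebra, $I\subset G[[t]]$ the Iwahori subgroup, $I^0$ its pro-unipotent radical, and $K_k$ the $k$-th congruence subgroup.

A \emph{module} is a discrete $\hg_\crit$-module on which the central element acts as $1$. Let $\BV_k$ be the module induced from the trivial representation of $t^k\fg[[t]]$, and $\BV=\BV_0$. We denote by $\bM$ the DG category of modules of \cite[Sect.~23]{FG3} and \cite{Ra3}. It is compactly generated by the $\BV_k$, and $G\ppart$ acts on it (strongly, at the critical level). It has a t-structure compatible with filtered colimits, and $\bM^+$ is the bounded below derived category of modules. A module is \emph{compact} if it is compact in $\bM$.

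Every oper on the punctured disc has a unique presentation
\begin{equation}\label{oper}
\nabla=\partial_z+p_{-1}+\sum_a v_a(z)\,p_a,\qquad v_a(z)=\sum_m v_{a,m}z^m .
\end{equation}
Here $p_{-1}\in\cg$ is principal nilpotent, and the $p_a$ are elements whose principal degrees $d_a$ are the exponents. By \cite{FF,Fr},
$$\fZ=\varprojlim\,\fZ_k,\qquad \fZ_k=\BC[\,v_{a,m}\mid m\ge -k(d_a+1)\,],$$
and $v_a(z)$ is the field $Y(S_a,z)$ of a $\fg[[t]]$-invariant vector $S_a\in\BV$ of degree $d_a+1$. The center acts on $\BV_k$ through $\fZ_k$, and $\BV_k$ is faithfully flat over $\fZ_k$; see \cite{EF} and \cite[Sect.~7]{FG2}.

Call a quotient $R$ of $\fZ$ \emph{finitely presented} if it is the quotient of some $\fZ_k$ by a finitely generated ideal. For $l\ge k$, such an $R$ has a finite resolution by free $\fZ_l$-modules of finite rank, since its equations involve finitely many variables. By flatness,
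\begin{equation}\label{compact gen}
\BV_l\otimes_\fZ R\ \text{ is compact for all } l\ge k.
\end{equation}

\ssec{The ring of formal solutions}
Let $\CE$ be the commutative ring with basis
$$z^c\,e^q\,\ell^r,\qquad c\in\BC,\quad q\in\bigcup_m z^{-1/m}\BC[z^{-1/m}],\quad r\ge0 .$$
The derivation $\theta=z\partial_z$ acts on it as the notation suggests, with $\ell=\log z$. The ring $\CE$ is free over $\BC[z^{\pm1}]$, and is a union of vector bundles with connection on $U$. For a vector space $W$ put $\CE_W=\CE\otimes_{\BC[z]}W[[z]]$.

Let $\Pi$ be the group of automorphisms of the differential ring $\CE_\BC$ over $\BC\pparz$. We use the formal theory of differential equations in the following form \cite[Ch.~3]{PS}. Every connection over $\BC\pparz$ acquires a horizontal basis over $\CE_\BC$. The group $\Pi$ preserves $\CE$ and acts on it locally finitely, and $(\CE_\BC)^\Pi=\BC\pparz$.

For several variables $\uz=(z_1,\dots,z_n)$, put
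$$O_n=\BC[\uz],\qquad \fm=(z_1,\dots,z_n),\qquad f=z_1\cdots z_n,\qquad
\CE^n_W=\CE^{\boxtimes n}\otimes_{O_n}W[[\uz]].$$
Let $E$ be a free $O_n[f^{-1}]$-module with a basis. A \emph{lattice} $\Lambda\subset E$ is $f^{-m}$ times the $O_n$-span of finitely many basis vectors. The subspaces $\Lambda\otimes W[[\uz]]$ of $E\otimes_{O_n}W[[\uz]]$ are also called lattices. A linear map between two spaces of the latter kind is \emph{continuous} if it maps each lattice into a lattice, $\fm$-adically continuously. A map to a discrete space is continuous if for each lattice $L$ it kills $\fm^kL$ for some $k$. An example is $\ct:\CE^n_W\to W$, the coefficient of the monomial $1$.

\begin{lem}\label{Poincare}
The de Rham complex $\Omega^\bullet\otimes\CE^n_W$ has a continuous homotopy $H$, natural in $W$, between the identity and the projector $\ct$ onto $W$.
\end{lem}

\begin{proof}
Let $n=1$. We construct $h:\CE_W\to\CE_W$ with $\theta h=1$ and $h\theta=1-\ct$, such that for each lattice $L$ there is a lattice $L'$ with
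\begin{equation}\label{estimate}
h(z^kL)\subset z^kL'\quad\text{for all }k\ge0 .
\end{equation}
Let $0\ne q\in z^{-1/m}\BC[z^{-1/m}]$. On the coefficient of $e^q$, the operator $\theta$ acts as $\theta(q)+\theta$. Since $\theta(q)^{-1}\in z^{1/m}\BC[[z^{1/m}]]$, this is inverted by the series $h=\sum_{i\geq0}(-\theta(q)^{-1}\theta)^i\theta(q)^{-1}$, which preserves each space $z^cW[[z^{1/m}]]\otimes\BC[\ell]_{\le r}$. For $q=0$, the operator $\theta$ acts on $z^c\BC[\ell]$ as $c+\partial_\ell$. We let $h$ act termwise, by $(c+\partial_\ell)^{-1}$ if $c\ne0$, and by integration from $0$ if $c=0$. The required properties hold in both cases.

For general $n$, naturality in $W$ defines $h$ and $\ct$ in each variable separately. These operators are continuous by \eqref{estimate}, and operators in different variables commute. We take for $H$ the tensor product of the $n$ homotopies.
\end{proof}

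\ssec{Bundles of solutions over opers}
Let $R$ be a commutative $\BC$-algebra, and $L$ a free $R\pparz$-module of finite rank with a connection along $z$. We call $L$ \emph{solvable} if there is a horizontal $\CE_R$-linear isomorphism
$$L\otimes_{R\pparz}\CE_R\simeq\Psi\otimes_R\CE_R$$
with $\Psi$ a finitely generated projective $R$-module. By Lemma \ref{Poincare}, $\Psi$ is then the module of horizontal sections of the left-hand side. So it carries an action of $\Pi$, and its formation commutes with tensor products and with any change of the ring $R$.

A quotient $R$ of $\fZ$ is \emph{admissible} if it is finitely presented and $V\otimes R\pparz$, with the connection \eqref{oper}, is solvable for all $V\in\Rep(\cG)$. We denote the module of solutions by $\Psi_R(V)$. For a character $\chi:\fZ\to\BC$ we write $\Psi_\chi(V)$.

A module $\CM$ is \emph{admissible} if on each finitely generated submodule $\CM'$ the center acts through an admissible quotient $R$. By base change, $\Psi_R(V)\otimes_R\CM'$ does not depend on the choice of $R$. The union of these modules is denoted by $\Psi(V)\otimes_\fZ\CM$. For a tuple $\uV=(V_1,\dots,V_n)$ we put $\Psi(\uV)=\Psi(V_1)\otimes\cdots\otimes\Psi(V_n)$. This is $\Psi(V_1\otimes\cdots\otimes V_n)$, equipped with an action of $\Pi^n$.

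The following is proved in Sect.~\ref{app}.

\begin{prop}\label{admissible}\hfill

\noindent{\em(1)} Let $\chi$ be a character of $\fZ_k$. For $m_0\gg0$, the connection \eqref{oper} over
$$R=\fZ_k/\bigl(v_{a,m}-\chi(v_{a,m})\mid m<m_0\bigr)$$
is gauge equivalent under $\cG(R[[z]])$ to the constant family $\chi$. In particular, $R$ is admissible, and $\Psi_R\simeq\Psi_\chi\otimes R$ as tensor functors with an action of $\Pi$.

\noindent{\em(2)} Let $\chi$ be any oper. A module on which every element of $\ker\chi$ acts locally nilpotently is admissible. In particular, irreducible modules are admissible.

\noindent{\em(3)} A module on which $\Lie(I)$ acts locally finitely is admissible.
\end{prop}

\section{Fusion in a category with a loop group action}\label{sect fusion}

\ssec{Conventions on D-modules}\label{conv D}
We write $\D(S)$ for the DG category of D-modules on $S$, with the $!$-tensor product. For smooth $S$, an $\CO$-module with a flat connection is regarded as an object of $\D(S)$ in such a way that $\CO_S$ is the unit. The constant sheaf $\BC_S$ is the unit shifted by $[-2\dim S]$. Let $j:U^n\to X^n$ and $i:\{0\}\to X^n$ be the embeddings, and $\Delta:X^{n-1}\to X^n$ a diagonal $z_s=z_{s+1}$.

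We will use induced right D-modules $\ind(\CP)=\CP\otimes_\CO\mathcal D_{X^n}$, see \cite[Sect.~2.1]{CHA}. Morphisms between them are differential operators. For a vector space $W$, a morphism $\ind(\CP)\to i_*W$ is a linear map $\CP\to W$ that kills $\fm^kw$ for each $w\in\CP$ and $k\gg0$. If $\CA$ has a flat connection, then $\BC_{X^n}\otimes\CA$ is represented by the complex
$$\DR(\CA)=\ind(\Omega^\bullet\otimes\CA),$$
placed in degrees $0,\dots,n$. If $\CA$ is $\CO$-flat, the map $\BC_{X^n}\to\Delta_*\BC_{X^{n-1}}$ tensored with $\CA$ is given by restriction of forms.

\ssec{The fusion family}\label{family}
Let $\CL^+_n\subset\CL_n$ be the groups over $X^n$ of maps to $G$ from the formal neighborhood, respectively the punctured formal neighborhood, of $\{z_1,\dots,z_n,0\}$. The quotient $\CL_n/\CL_n^+$ is ind-proper over $X^n$. Expansion at $0$ is a homomorphism $\CL^+_n\to G[[t]]\times X^n$. So for a category $\bC$ with an action of $G[[t]]$ we can form the $\D(X^n)$-module category
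$$\bH_n(\bC)=\D_\crit(\CL_n)\underset{\D(\CL^+_n)}\otimes\bigl(\D(X^n)\otimes\bC\bigr).$$
The unit section gives a functor $e_n:\D(X^n)\otimes\bC\to\bH_n(\bC)$. The restrictions of $\bH_n(\bC)$ along $\Delta$, $i$ and $j$ are, respectively,
$$\bH_{n-1}(\bC),\qquad\bH_0(\bC),\qquad\D_\crit(\Gr_{G,U^n})\otimes\bH_0(\bC).$$

The construction $\bH_n$ preserves fully faithful functors. Indeed, it consists in tensoring with a dualizable category and taking $G[[t]]$-coinvariants. The latter coincide with invariants \cite{Ber}, and so are given by a limit.

Now let $\bC$ be acted on by $G\ppart$ at the critical level. Then we have the action functor $\act:\bH_0(\bC)\to\bC$. There is an equivalence $\bH_0(\bC)\simeq\D(\Gr_G)\otimes\bC$, natural in $\bC$, that turns $\act$ into de Rham cohomology along $\Gr_G$. Hence $\act$ has the right adjoint $\act^R=\omega_{\Gr_G}\boxtimes(-)$, which is also natural in $\bC$.

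\ssec{Pairings}\label{pairings}
For $\uV=(V_1,\dots,V_n)$ let $\CF_\uV\in\D_\crit(\Gr_{G,X^n})$ be the fusion product of the Satake sheaves \cite{MV}, normalized so that its $!$-fibers over points of $X^n$ lie in degree $0$. Let $\CE'$ be a free $O_n[f^{-1}]$-module with a flat connection. For $\CM,\CN\in\bC$ set
\begin{align*}
\CK_{\uV,\CE'}(\CM)&=\BC_{X^n}\otimes j_*\bigl((\CF_\uV\otimes\CE')\boxtimes e_0(\CM)\bigr)\in\bH_n(\bC),\\
\Pair_{\uV,\CE'}(\CM,\CN)&=\RHom_{\bH_n(\bC)}\bigl(\CK_{\uV,\CE'}(\CM),\,i_*\act^R(\CN)\bigr).
\end{align*}
When $\CE'=\CE^{\boxtimes n}$ we omit it from the notation. The complexes $\Pair_\uV(\CM,\CN)$ are functorial in $\uV$, $\CM$ and $\CN$, and carry the following structures.

\smallskip
\noindent(a) \emph{Galois action.} The group $\Pi^n$ acts through its action on $\CE^{\boxtimes n}$.

\smallskip
\noindent(b) \emph{Collisions.} Let $\uV'=(\dots,V_s\otimes V_{s+1},\dots)$. The map $\BC_{X^n}\to\Delta_*\BC_{X^{n-1}}$, the isomorphism $\Delta^!\CF_\uV\simeq\CF_{\uV'}$ and the product in $\CE$ give a map $\CK_\uV(\CM)\to\Delta_*\CK_{\uV'}(\CM)$. Hence we obtain $\Pair_{\uV'}(\CM,\CN)\to\Pair_\uV(\CM,\CN)$.

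\smallskip
\noindent(c) \emph{Unit.} For the trivial representation, $\CK_\BC(\CM)=e_1(\DR(\CE)\boxtimes\CM)$. The functional $\ct$ defines a map $\DR(\CE)\to i_*\BC$. We obtain a pairing
$$1_\CM:\CK_\BC(\CM)\to i_*e_0(\CM)\to i_*\act^R(\CM),$$
natural in $\CM$.

\smallskip
An equivariant functor $\Phi:\bC\to\bC'$ induces maps
\begin{equation}\label{functoriality}
\Pair_\uV(\CM,\CN)\to\Pair_\uV(\Phi(\CM),\Phi(\CN))
\end{equation}
compatible with (a), (b) and (c), because $\bH_n(\Phi)$ is $\D(X^n)$-linear and commutes with $e_n$ and $\act^R$. If $\Phi$ is fully faithful, these maps are isomorphisms.

\ssec{Statement of the main theorem}
For the rest of Part I we take $\bC=\bM$.

\begin{thm}\label{main}
For every admissible module $\CM$ there is a pairing
$$c_{\uV,\CM}\in H^0\Pair_\uV\bigl(\CM,\Psi(\uV)\otimes_\fZ\CM\bigr),$$
natural in $\uV$ and $\CM$, with the following properties.

\noindent{\em(1)} The induced map
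\begin{equation}\label{main map}
\RHom\bigl(\Psi(\uV)\otimes_\fZ\CM,\CN\bigr)\to\Pair_\uV(\CM,\CN)
\end{equation}
is an isomorphism for all $\CN\in\bM^+$. If $\CM$ is compact, it is an isomorphism for all $\CN\in\bM$.

\noindent{\em(2)} On cohomology, \eqref{main map} is $\Pi^n$-equivariant, and it identifies the collision map with the map induced by $\Psi(V_s)\otimes\Psi(V_{s+1})\simeq\Psi(V_s\otimes V_{s+1})$. Moreover, $c_{\BC,\CM}=1_\CM$.
\end{thm}

Without admissibility the solutions need not form a vector bundle. The pairings are nevertheless governed by the universal oper. The next statement applies, for example, to the generators $\BV_k$ of $\bM$.

\begin{thm}\label{general}
Let $\CM$ be any compact module, $\CN\in\bM$, and $\CE'$ a vector bundle with connection on $U$. Equip
$$T^q=(V\otimes\CE')^\vee\otimes_{\BC[z^{\pm1}]}\Ext^q(\CM,\CN)\pparz$$
with the connection $\nabla$ dual to \eqref{oper} and to that of $\CE'$, where $\fZ$ acts through $\CM$. Then there are natural exact sequences
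$$0\to\on{coker}(\nabla|T^q)\to H^q\Pair_{V,\CE'}(\CM,\CN)\to\ker(\nabla|T^{q+1})\to0 .$$
\end{thm}

\section{Interpretation of pairings as chiral pairings}\label{sect chiral}

\ssec{Modules at moving points}\label{moving}
Put $p=\prod_s(t-z_s)$. Let $\hg_n$ be the critical central extension of $\fg\otimes O_n[t,(tp)^{-1}]$, defined by the sum of the residues at $z_1,\dots,z_n,0$. A $\hg_n$-module is discrete if each vector is killed by $\fg\otimes(tp)^kO_n[t]$ for some $k$. Let $\hg'_n\subset\hg_n$ be the preimage of $\fg\otimes O_n[t,t^{-1}]$. For a module $\CM$ put
$$\vac(\CM)=\Ind_{\hg'_n}^{\hg_n}(O_n\otimes\CM),$$
with the connection for which $1\otimes\CM$ is horizontal. Similarly, let $\BV_{X^n}$ be the vacuum module at the points $z_1,\dots,z_n$, induced from $\fg\otimes O_n[t]$ to the extension of $\fg\otimes O_n[t,p^{-1}]$. The vector $S_a$, inserted at $z_s$, defines an endomorphism $S_a^{(s)}$ of $\BV_{X^n}$.

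We rely on the following three facts, all compatible with restriction to diagonals. The first two describe the unital factorization category of Kac-Moody modules; see \cite[Appendices B and C]{GLC2}, in particular Sect.~B.14 there.

\smallskip
\noindent(A) There is a $\D(X^n)$-module category $\bM_n$ with an action of $\CL_n$ at the critical level. The category $\bM_n^\qc=\QCoh(X^n)\otimes_{\D(X^n)}\bM_n$ is related to discrete $\hg_n$-modules as $\bM$ is to modules. It is compactly generated by the modules induced from $\fg\otimes(tp)^kO_n[t]$. The heart of $\bM_n$ consists of discrete $\hg_n$-modules with a compatible right D-module structure. The fiber of $\bM_n$ at $0$ is $\bM$. Its restriction to $U^n$ is the tensor product of $\bM$ with the analogous category for the points $z_1,\dots,z_n$ alone.

\smallskip
\noindent(B) The construction $\vac$ (insertion of the vacuum) defines a $\D(X^n)$-linear, $\CL_n^+$-equivariant functor $\D(X^n)\otimes\bM\to\bM_n$. Over $0$ it is the identity, and over $U^n$ it is $\CM\mapsto\BV_{U^n}\boxtimes\CM$. The equivariance expresses the fact that $\vac$ is restriction followed by induction, along two homomorphisms which, after completion, are compatible with the Harish-Chandra structures for $\CL_n^+$.

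\smallskip
\noindent(C) There is an isomorphism, natural in $\uV$ and tautological for trivial representations,
$$\CF_\uV\star\BV_{X^n}\simeq V_1\otimes\cdots\otimes V_n\otimes\BV_{X^n}.$$
The connection along $z_s$ on the right is that of $\BV_{X^n}$ plus $p_{-1}+\sum_ap_a\otimes S^{(s)}_a$, where $\cg$ acts on $V_s$. This is the theorem of Beilinson and Drinfeld \cite[Sects.~5.5--5.6]{BD}; for the factorizable form see \cite{Ra1} and \cite[Sect.~5]{GLC2}.

\begin{lem}\label{vac}\hfill

\noindent{\em(1)} For a module $\CM$, the $O_n$-module $\vac(\CM)$ is flat, and $\vac(\CM)/\fm^k=(O_n/\fm^k)\otimes\CM$.

\noindent{\em(2)} If $\CM$ is compact, then $\vac(\CM)$ is compact in $\bM_n^\qc$.

\noindent{\em(3)} The functor $\vac$ has a continuous right adjoint, which is $\D(X^n)$-linear and $\CL^+_n$-equivariant.
\end{lem}

\begin{proof}
We have $\hg_n/\hg'_n=\fg\otimes\bigl(O_n[t,p^{-1}]/O_n[t]\bigr)[t^{-1}]$. This is a filtered colimit of free $O_n$-modules, so flatness follows from the PBW theorem. Modulo $\fm^k$ the element $p$ is invertible in $O_n[t,t^{-1}]$, so $\hg'_n/\fm^k=\hg_n/\fm^k$. This proves (1).

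It suffices to prove (2) for $\CM=\BV_k$. The module $\vac(\BV_k)$ is induced from $\fg\otimes t^kO_n[t]$. This algebra contains $\fg\otimes(tp)^kO_n[t]$ as an ideal, with a quotient that is free of finite rank over $O_n$. The Chevalley complex of the quotient resolves $\vac(\BV_k)$ by finitely many of the compact generators in (A).

By (2), the right adjoint of $\QCoh(X^n)\otimes\bM\to\bM_n^\qc$ is continuous. It is $\QCoh(X^n)$-linear because $\QCoh(X^n)$ is rigid. A linear adjunction is preserved by base change, and adjoints are unique. Therefore the right adjoint inherits the descent data of $\vac$, both for the infinitesimal groupoid of $X^n$ and for the group $\CL^+_n$ (cf.\ \cite[Appendix B]{Ra4}). This proves (3).
\end{proof}

\ssec{The comparison}
For a module $\CM$, consider the $\hg_n$-module
$$\CA(\CM)=V_1\otimes\cdots\otimes V_n\otimes\CE'\otimes_{O_n}\vac(\CM).$$
The operators $S_a^{(s)}$ act on $\vac(\CM)[f^{-1}]=\BV_{U^n}\boxtimes\CM$ through the first factor. We give $\CA(\CM)$ the connection that combines those of $\CE'$ and of (C).

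\begin{prop}\label{comparison}
There is a natural isomorphism
$$\Pair_{\uV,\CE'}(\CM,\CN)\simeq\RHom_{\bM_n}\bigl(\DR(\CA(\CM)),\,i_*\CN\bigr).$$
For $\CE'=\CE^{\boxtimes n}$ it is $\Pi^n$-equivariant. Collisions correspond to restriction of forms followed by the product in $\CE$, and $1_\CM$ corresponds to $\vac(\ct\boxtimes\on{id}_\CM)$.
\end{prop}

\begin{proof}
Let $\Gamma_n$ be the composition
$$\bH_n(\bM)\xrightarrow{\on{id}\otimes\vac}\D_\crit(\CL_n)\underset{\D(\CL_n^+)}\otimes\bM_n\longrightarrow\bM_n ,$$
where the second arrow is the action. The first arrow has a continuous $\D(X^n)$-linear right adjoint by Lemma \ref{vac}(3). So does the second: it identifies with the functor $\D(\CL_n/\CL_n^+)\otimes_{\D(X^n)}\bM_n\to\bM_n$ of direct image along an ind-proper map.

Thus $(\Gamma_n,\Gamma_n^R)$ is a $\D(X^n)$-linear adjunction. By (B), its fiber at $0$ is $(\act,\act^R)$. Linearity gives $\Gamma_n^R\circ i_*\simeq i_*\circ\act^R$, whence
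$$\Pair_{\uV,\CE'}(\CM,\CN)\simeq\RHom_{\bM_n}\bigl(\Gamma_n(\CK_{\uV,\CE'}(\CM)),\,i_*\CN\bigr).$$
By linearity, $\Gamma_n$ also commutes with $j_*$. Over $U^n$ it sends $\CF_\uV\boxtimes e_0(\CM)$ to $(\CF_\uV\star\BV_{U^n})\boxtimes\CM$, by (B). So (C) gives $\Gamma_n(\CK_{\uV,\CE'}(\CM))\simeq\BC_{X^n}\otimes\CA(\CM)$.

The remaining assertions follow from Sect.~\ref{conv D}, since $\Gamma_n$ is linear, restricts to $\Gamma_{n-1}$ on a diagonal, and satisfies $\Gamma_n\circ e_n=\vac$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sect proof}

We now compute the right-hand side of Proposition \ref{comparison} by expanding in powers of $\uz$. This is a derived and irregular version of \cite[Proposition 3.4]{FG1}.

\ssec{Expansion at the origin}
Let $\CM$ be a module on which $\fZ$ acts through a quotient $R$ of some $\fZ_k$. Lemma \ref{vac}(1) gives a horizontal map of $\hg_n$-modules
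$$\epsilon:\vac(\CM)[f^{-1}]\to\CM[[\uz]][f^{-1}].$$
On the target, $\hg_n$ acts by expanding each $(t-z_s)^{-1}$ in non-negative powers of $z_s$.

\begin{lem}\label{expansion}
We have $\epsilon\circ S^{(s)}_a=v_a(z_s)\circ\epsilon$.
\end{lem}

\begin{proof}
Both sides are maps of $\hg_n[f^{-1}]$-modules, because the coefficients of $v_a$ are central. So it suffices to compare them on $1\otimes\CM$. This involves only the point $z_s$, and we may assume that $n=1$. We claim that $\epsilon(S\otimes w)=Y(S,z)w$ for all $S\in\BV$ and $w\in\CM$.

This is clear for the vacuum vector. For $\xi\in\fg$ and $r\ge1$, let $\xi'$ and $\xi''$ be the expansions of $\xi\otimes(t-z)^{-r}$ in non-negative powers of $z$ and of $t$, respectively. Applying $\xi\otimes(t-z)^{-r}$ to $S\otimes w$, we find
$$\epsilon(\xi_{-r}S\otimes w)=\xi'\cdot\epsilon(S\otimes w)-\epsilon(S\otimes\xi''w).$$
This is the recursion that defines $Y(\xi_{-r}S,z)$ as a normally ordered product. The claim follows by induction, and $S=S_a$ gives the lemma.
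\end{proof}

\ssec{A spectral sequence}
Put $E=V_1\otimes\cdots\otimes V_n\otimes\CE'$ and $\widehat\CA=E\otimes_{O_n}R[[\uz]]$. We give $\widehat\CA$ the connection that combines that of $\CE'$ with \eqref{oper} in each variable. Let $\Hom^c_R$ denote continuous $R$-linear maps.

\begin{prop}\label{spectral}
If $\CM$ is compact, then for every $\CN\in\bM$ there is a spectral sequence
$$E_1^{-r,q}=\Hom^c_R\bigl(\Omega^r\otimes\widehat\CA,\ \Ext^q(\CM,\CN)\bigr)\ \Longrightarrow\ H^{q-r}\Pair_{\uV,\CE'}(\CM,\CN),\qquad 0\le r\le n,$$
in which $d_1$ is dual to the de Rham differential of $\widehat\CA$.
\end{prop}

\begin{proof}
By Proposition \ref{comparison}, the stupid filtration of $\DR(\CA(\CM))$ gives a spectral sequence with finitely many columns and
$$E_1^{-r,q}=\Ext^q\bigl(\ind(\Omega^r\otimes\CA(\CM)),i_*\CN\bigr).$$
For a lattice $\Lambda\subset\Omega^r\otimes E$ put $\CP_\Lambda=\Lambda\otimes_{O_n}\vac(\CM)$. By Lemma \ref{vac} it is flat and compact, and $\CP_\Lambda/\fm^k=(\Lambda/\fm^k)\otimes\CM$.

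The image of $i_*\CN$ in $\bM_n^\qc$ is $\on{colim}_k\,(O_n/\fm^k)^*\otimes\CN$. The functor $\CN\mapsto(O_n/\fm^k)^*\otimes\CN$ is right adjoint to the functor $\bM_n^\qc\to\bM$ of derived reduction modulo $\fm^k$. By compactness and flatness,
\begin{equation}\label{lattice Ext}
\begin{split}
\Ext^q(\ind(\CP_\Lambda),i_*\CN)&=\on{colim}_k\,\Ext^q(\CP_\Lambda/\fm^k,\CN)\\
&=\on{colim}_k\,\Hom_R\bigl((\Lambda/\fm^k)\otimes R,\Ext^q(\CM,\CN)\bigr).
\end{split}
\end{equation}
The first identification is induced by the morphisms $u_k:\ind(\CP_\Lambda)\to i_*(\CP_\Lambda/\fm^k)$ that correspond to the projections $\CP_\Lambda\to\CP_\Lambda/\fm^k$.

The module $\Omega^r\otimes\CA(\CM)$ is a direct sum of copies of $\vac(\CM)[f^{-1}]=\bigcup_mf^{-m}\vac(\CM)$. In the corresponding towers of groups \eqref{lattice Ext} the transition maps are surjective, since $f$ acts surjectively on $\on{colim}_k(O_n/\fm^k)^*$. So no $\varprojlim^1$ occurs, and $E_1^{-r,q}$ is the limit of the groups \eqref{lattice Ext} over all $\Lambda$. This is the asserted space of continuous maps.

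It remains to find $d_1$. The module $\vac(\CM)$ is finitely generated, so the de Rham differential $d$ maps $\CP_\Lambda$ into some $\CP_{\Lambda'}$. Being of order one, it induces maps $\bar d:\CP_\Lambda/\fm^{k+1}\to\CP_{\Lambda'}/\fm^k$. We have $u_k\circ d=i_*(\bar d)\circ u_{k+1}$. This is an identity in the heart of $\bM_n$ that does not involve $\CN$, so $d_1$ is induced by the maps $\bar d$. By Lemma \ref{expansion}, $\bar d$ is obtained from the de Rham differential of $\widehat\CA$ by applying $\otimes_R\CM$.
\end{proof}

For $n=1$ and $\CE'$ of finite rank, the residue pairing identifies the two columns of the spectral sequence with $T^q$ and $T^qdz$, and $d_1$ with $\pm\nabla$. This proves Theorem \ref{general}.

\ssec{A canonical pairing}
From now on $\CE'=\CE^{\boxtimes n}$. Suppose that $\fZ$ acts on $\CM$ through an admissible quotient $R$. Solvability, used in each variable, gives a horizontal isomorphism
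\begin{equation}\label{trivialization}
\widehat\CA\simeq\CE^n_{\Psi_R(\uV)}.
\end{equation}
It is linear over $\CE^n_R$, and hence continuous in both directions. Put $W=\Psi_R(\uV)\otimes_R\CM$, and consider the composition
\begin{equation}\label{can}
\CA(\CM)\xrightarrow{\ \epsilon\ }E\otimes_{O_n}\CM[[\uz]]\simeq\CE^n_W\xrightarrow{\ \ct\ }W.
\end{equation}
On each $\CP_\Lambda$ it factors through a map of modules $\CP_\Lambda/\fm^k\to W$. So it defines a morphism $\ind(\CA(\CM))\to i_*W$, that is, a map of complexes
$$c_{\uV,\CM}:\DR(\CA(\CM))\to i_*W .$$
This map is natural in $\uV$ and $\CM$, and independent of $R$. For a general admissible $\CM$ we take the union over finitely generated submodules. By Proposition \ref{comparison}, $c_{\uV,\CM}$ is a pairing.

\ssec{Proof of Theorem \ref{main}(1)}
Suppose first that $\CM$ is compact. It is then finitely generated, so $\fZ$ acts on it through an admissible $R$. By \eqref{trivialization} and Lemma \ref{Poincare}, the map $\ct:\Omega^\bullet\otimes\widehat\CA\to\Psi_R(\uV)$ is a continuous $R$-linear homotopy equivalence. Hence in Proposition \ref{spectral} we have $E_2^{-r,q}=0$ for $r>0$, and composition with $\ct$ is an isomorphism
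$$\Ext^q(W,\CN)=\Hom_R\bigl(\Psi_R(\uV),\Ext^q(\CM,\CN)\bigr)\xrightarrow{\ \sim\ }E_2^{0,q}=H^q\Pair_\uV(\CM,\CN).$$
By construction, this is the map \eqref{main map}.

Now let $\CN\in\bM^+$, and let $\CQ(\CM)$ be the cone of $c_{\uV,\CM}$. It is a complex in the heart of $\bM_n$, placed in degrees $-1,\dots,n$. As a functor of $\CM$ it is exact and commutes with filtered colimits. We must show that $F(\CM)=\RHom(\CQ(\CM),i_*\CN)$ vanishes. Since $F$ takes filtered colimits to limits, we may assume that $\fZ$ acts on $\CM$ through an admissible $R$.

Then $\CM$ is a quotient of a direct sum of modules $\BV_l\otimes_\fZ R$. On this sum $F$ vanishes, by \eqref{compact gen} and the compact case. The center acts on the kernel $\CM_1$ through $R$, and $F(\CM)\simeq F(\CM_1)[-1]$. Iterating, we get $F(\CM)\simeq F(\CM_m)[-m]$ for all $m$. If $\CN$ lies in degrees $\ge b$, then every $F(\CM_m)$ lies in degrees $\ge b-n$. Hence $F(\CM)=0$. \qed

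\ssec{Proof of Theorem \ref{main}(2)}
Let $\phi:\CE^n_W\to W$ be any continuous map that is natural in $W$ and is the identity on $W$. By Lemma \ref{Poincare},
$$\phi-\ct=\phi\circ(1-\ct)=(\phi\circ H)\circ d .$$
Therefore, replacing $\ct$ by $\phi$ in \eqref{can} gives a map of complexes $c^\phi$ homotopic to $c=c_{\uV,\CM}$. The homotopy is natural in $\CM$.

Under \eqref{trivialization}, an element $\gamma\in\Pi^n$ acts diagonally on $\CE^{\boxtimes n}$ and $\Psi_R(\uV)$. So $c\circ\gamma=\gamma\circ c^\phi$, where $\phi$ is $\ct$ composed with the action of $\gamma$ on $\CE^{\boxtimes n}$. This proves the equivariance.

Both $\epsilon$ and \eqref{trivialization} are compatible with restriction to a diagonal. So the image of $c_{\uV',\CM}$ under the collision map is $c^\phi$, where $\phi$ is the composition of the restriction $\CE_W^n\to\CE_W^{n-1}$ with $\ct$. This proves the assertion about collisions.

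Finally, for the trivial representation \eqref{can} is $\ct\circ\epsilon$, which is the map $\vac(\ct\boxtimes\on{id}_\CM)$. \qed

\vspace*{8mm}
\centerline{\bf\large Part II: Applications}

\section{Convolution with irregular nearby cycles}\label{sect conv}

\ssec{Proper pairs}
Let $J\subset G[[t]]$ be a closed subgroup containing some $K_k$, and $\psi$ a multiplicative local system on $J/K_k$. We write $\Ind_{J'}^{J''}=\D(J'')\otimes_{\D(J')}(-)$ for induction of categorical representations. Call $(J,\psi)$ \emph{proper} if, for every category $\bC$ with an action of $G[[t]]$, the action functor
$$\alpha:\Ind_J^{G[[t]]}(\bC^{J,\psi})\to\bC$$
has a continuous right adjoint. Such an adjoint is automatically equivariant.

\begin{prop}\label{criterion}
Let $K_k\subset A\subset J\subset P\subset G[[t]]$, with $P$ parahoric and $A$ pro-unipotent and normal in $P$. Let $\psi_A\in\Hom(A/K_k,\BG_a)$ be the character defining $\psi|_A$, and $P_\psi\supset J$ its stabilizer in $P$. Suppose that the $P$-orbit of $\psi_A$ is closed and that the variety $P_\psi/J$ is proper. Then $(J,\psi)$ is proper.
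\end{prop}

\begin{proof}
The functor $\alpha$ is a composition of functors induced from
$$\bC^{J,\psi}\to\bC^{A,\psi},\qquad
\Ind_J^{P_\psi}\bC^{A,\psi}\to\bC^{A,\psi},\qquad
\Ind_{P_\psi}^P\bC^{A,\psi}\to\bC,\qquad
\Ind_P^{G[[t]]}\bC\to\bC .$$
It suffices to find a continuous right adjoint to each of them. For the first it is $*$-averaging. The second and the fourth are direct images along the proper varieties $P_\psi/J$ and $G[[t]]/P$.

For the third we use the Fourier transform, as in \cite{Ber}. Let $Y=\Hom(A/K_k,\BG_a)$, and let $A'\subset A$ be the common kernel of these characters. The embedding $\bC^{A'}\to\bC$ has a continuous right adjoint. The action of the vector group $A/A'$ makes $\bC^{A'}$ a $P$-equivariant $\D(Y)$-module category, whose fiber at $\psi_A$ is $\bC^{A,\psi}$. By equivariance, its restriction to the orbit $\iota:P/P_\psi\to Y$ is $\Ind_{P_\psi}^P\bC^{A,\psi}$, and the action functor to $\bC^{A'}$ is $\iota_*$. As $\iota$ is a closed embedding, $\iota^!$ is a continuous right adjoint.
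\end{proof}

\ssec{Examples}\label{examples}
The following pairs are proper.

\smallskip
\noindent(i) $J=I$, with $\psi$ given by an arbitrary $\lambda\in\fh^*$. Take $P=I$ and $A=I^0$, so that $\psi_A=0$.

\smallskip
\noindent(ii) $J=I^0$, with $\psi$ non-trivial on each simple affine root subgroup. Take $P=I$ and $A=I^0$. The orbit is a non-zero fiber of the monomial on $Y$ whose exponents are the coefficients of the minimal imaginary root, and $P_\psi=I^0$.

\smallskip
\noindent(iii) $J=T[[t]]\cdot K_m$ with $m\geq1$, and $\psi$ given by the character $y\mapsto\on{Res}\,(\xi,y)\,dt$ of $\Lie(J)$, where $\xi\in t^{-2m}\fh[[t]]$ has a regular leading coefficient. Take $P=G[[t]]$, $A=K_m$ and $k=2m$. Then $Y\simeq\fg[t]/t^m$, the orbit is a fiber of the map to $(\fg/\!/G)(\BC[t]/t^m)$, and $P_\psi=J$.

\smallskip
Examples (ii) and (iii) lead to irregular opers, cf.\ \cite{Zh,FFT}.

\ssec{Statement of the theorem}
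Let $\Gr_{G,X;J}$ be the quotient of $\CL_1$ by the preimage of $J$ in $\CL_1^+$, as in \cite{FG1}. Over $U$ it is $\Gr_{G,U}\times G\ppart/J$, and its fiber at $0$ is $G\ppart/J$. We consider D-modules on these spaces twisted by the critical level and by $\psi$. Let $\delta_\psi$ be the delta-function at the unit of $G\ppart/J$, and set
$$\CG_V=\BC_X\otimes j_*\bigl((\CF_V\otimes\CE)\boxtimes\delta_\psi\bigr),\qquad\CZ_V^{J,\psi}=i^*\CG_V .$$
The restriction is defined because $\CG_V$ is ind-holonomic. It carries an action of $\Pi$.

We have $\CE=\bigoplus\CE'[\ell]$, where $\CE'$ runs over the line bundles $z^c\CO_U$, $c\in\BC/\BZ$, and a family of bundles that are purely irregular at $0$. By \cite{Be}, $\CZ_V^{J,\psi}$ is the sum of the unipotent nearby cycles of the D-modules $(\CF_V\otimes\CE')\boxtimes\delta_\psi$. So it lies in degree $0$; it is the D-module of irregular nearby cycles of \cite{De}.

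\begin{thm}\label{conv}
Let $(J,\psi)$ be proper, and let $\bC$ be any category with an action of $G\ppart$ at the critical level. For $\CM\in\bC^{J,\psi}$ and $\CN\in\bC$ there is a natural $\Pi$-equivariant isomorphism
$$\Pair_V(\CM,\CN)\simeq\RHom\bigl(\CZ_V^{J,\psi}\underset{J}\star\CM,\ \CN\bigr).$$
\end{thm}

\begin{proof}
Applying $\bH_1$ to $(\alpha,\alpha^R)$, we obtain a $\D(X)$-linear adjunction whose left adjoint is
$$\bH_1(\alpha):\D_{\crit,\psi}(\Gr_{G,X;J})\otimes\bC^{J,\psi}\to\bH_1(\bC).$$
This functor sends $\CG_V\boxtimes\CM$ to $\CK_V(\CM)$. Hence
$$\Pair_V(\CM,\CN)=\RHom(\CG_V\boxtimes\CM,\,i_*\CN'),\qquad\CN'=\bH_0(\alpha^R)(\act^R\CN).$$

Let $\CG$ be a holonomic complex with support of finite type. Then $\CG$ and $i^*\CG$ are compact. By Verdier duality and the projection formula, the continuous functors $\RHom(\CG,i_*(-))$ and $\RHom(i^*\CG,-)$ agree on all D-modules. They still agree after tensoring with $\bC^{J,\psi}$. Applying $\RHom(\CM,-)$, we get
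$$\RHom(\CG\boxtimes\CM,i_*\CN')=\RHom(i^*\CG\boxtimes\CM,\CN').$$
Passing to the colimit, the same holds for $\CG=\CG_V$. Finally, $\CN\mapsto\CN'$ is right adjoint to $\act\circ\,\bH_0(\alpha)$, which is the convolution functor.
\end{proof}

\begin{cor}\label{conv cor}
Let $(J,\psi)$ be proper, and $\CM$ an admissible $(J,\psi)$-equivariant module. Then $\CZ_V^{J,\psi}\star\CM$ has no cohomology outside degree $0$, and there is a natural $\Pi$-equivariant isomorphism
$$H^0\bigl(\CZ_V^{J,\psi}\underset{J}\star\CM\bigr)\simeq\Psi(V)\otimes_\fZ\CM .$$
This applies to all equivariant modules with a generalized central character, and in Example {\em(i)} to all equivariant modules.
\end{cor}

\begin{proof}
By Theorem \ref{conv}, the pairing $c_{V,\CM}$ is a map $\CZ_V^{J,\psi}\star\CM\to\Psi(V)\otimes_\fZ\CM$. By Theorem \ref{main}, it is $\Pi$-equivariant, and its cone has no non-zero maps to $\bM^+$. So all truncations $\tau^{\ge m}$ of the cone vanish. The last assertion follows from Proposition \ref{admissible}.
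\end{proof}

\ssec{The Iwahori case}
Let $J=I$ and let $\psi$ be trivial. Then $\CF_V\boxtimes\delta_\psi$ is regular, and its nearby cycles are unipotent \cite{Ga}. So only $\CE'=\CO_U$ contributes, and $\CZ_V^{I,\psi}=\CZ_V$. On the spectral side, the connection has a lattice with nilpotent residue $N$, whose fiber at the origin is the bundle $\CV$ of \cite{FG1}. By Sect.~\ref{regular}, the map $w\mapsto\exp(-\ell N)w$ identifies $\CV$ with $\Psi(V)$. Thus Corollary \ref{conv cor} gives \eqref{FG formula}. Equivariance under the translations of $\ell$ gives the matching of the monodromy operators.

Our compatibility with tensor products is expressed through collisions. We have not compared it with the isomorphism $\CZ_V\star\CZ_W\simeq\CZ_{V\otimes W}$, which is used for this purpose in \cite{FG1}.

\medskip
\noindent{\it Remark.} The example of $G=\BG_m$ and $J=K_1$, with $\psi$ trivial, shows why a condition on $(J,\psi)$ is imposed. For the standard character $V$, the support of $\CF_V\boxtimes\delta_\psi$ is the graph of $z\mapsto(-z)^{\pm1}$. It is closed in $X\times\BG_m$, so the nearby cycles vanish. This is the reason for stating Theorem \ref{main} in terms of pairings.

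\section{Recovering the local system}\label{sect rigid}

\ssec{Statement of the theorem}
For an oper $\chi$, let $\bM_\chi\subset\bM$ be the smallest full cocomplete DG subcategory containing the modules with central character $\chi$. It is non-zero, by the faithful flatness of $\BV_k$.

It is also stable under $G\ppart$. Indeed, the convolution of a compact object of $\D_\crit(G\ppart)$ with a module is bounded below \cite{FG3,Ra3}, so it is built from its cohomologies by extensions and colimits. If the module has central character $\chi$, so do these cohomologies, because $G\ppart$ acts trivially on $\fZ$.

\begin{thm}\label{rigid}
Let $\bC\subset\bM$ be a full $G\ppart$-stable subcategory, and $\Phi:\bC\to\bM$ an equivariant functor. Let $\CM\in\bC$ be a module with central character $\chi_1$, and suppose that $\Phi(\CM)$ is a non-zero object of $\bM_{\chi_2}$. Then the $\cG$-local systems $\sigma_{\chi_1}$ and $\sigma_{\chi_2}$ are isomorphic.
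\end{thm}

No exactness or boundedness is assumed of $\Phi$. A non-zero functor out of $\bM_{\chi_1}$ is non-zero on one of the generators, so we obtain:

\begin{cor}\label{orth}
If $\sigma_{\chi_1}\not\simeq\sigma_{\chi_2}$, every $G\ppart$-equivariant functor $\bM_{\chi_1}\to\bM_{\chi_2}$ is zero. In particular, the $G\ppart$-category $\bM_\chi$ determines $\sigma_\chi$ up to isomorphism.
\end{cor}

\ssec{A test module}
Put $\CN=\Phi(\CM)$. For a compact module $\CM'$, each $y\in\ker\chi_2$ acts locally nilpotently on $\Ext^\bullet(\CM',\CN)$, through its action on $\CM'$. Indeed, this property of $\CN$ holds for the generators of $\bM_{\chi_2}$, and is preserved by shifts, cones and direct sums.

Choose $k$ with $\Ext^\bullet(\BV_k,\CN)\ne0$. If $y\in\fZ$ vanishes in $\fZ_k$, then $y-\chi_2(y)$ acts on this space both as a scalar and locally nilpotently. So $\chi_2$ factors through $\fZ_k$. Let $R=\fZ_k/(y_1,\dots,y_r)$ be the ring given by Proposition \ref{admissible}(1) for $\chi_2$, and put $\CM_s=\BV_k/(y_1,\dots,y_s)$. The $y_s$ form a regular sequence, so flatness gives exact sequences of compact modules
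$$0\to\CM_{s-1}\xrightarrow{\ y_s\ }\CM_{s-1}\to\CM_s\to0 .$$
A locally nilpotent operator on a non-zero space is not invertible. By induction, $\Ext^\bullet(\CM_s,\CN)\ne0$ for all $s$.

We thus have a compact admissible module $\CM'=\CM_r$ and a non-zero class $u\in\Ext^q(\CM',\CN)$. Fix a $\BC$-linear functional $\mu$ on $\Ext^q(\CM',\CN)$ with $\mu(u)=1$.

\ssec{End of proof of Theorem \ref{rigid}}
Identify the fiber functors $\Psi_{\chi_1}$ and $\Psi_{\chi_2}$ on $\Rep(\cG)$ with the standard one. The actions of $\Pi$ become homomorphisms $\rho_1,\rho_2:\Pi\to\cG(\BC)$. The connection attached to $\chi$ and $V$ is $(\Psi_\chi(V)\otimes\CE_\BC)^\Pi$, compatibly with tensor products. So it suffices to show that $\rho_1$ and $\rho_2$ are conjugate.

Pairings computed in $\bC$ and in $\bM$ coincide, by Sect.~\ref{pairings}. For a tuple $\uV$, let $\tau_\uV$ be the composition
\begin{align*}
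\Psi_{\chi_1}(\uV)^*&\to\Hom\bigl(\Psi_{\chi_1}(\uV)\otimes\CM,\CM\bigr)\to H^0\Pair_\uV(\CM,\CM)\xrightarrow{\ \Phi\ }H^0\Pair_\uV(\CN,\CN)\\
&\xrightarrow{\ u\ }H^q\Pair_\uV(\CM',\CN)\simeq\Psi_{\chi_2}(\uV)^*\otimes\Ext^q(\CM',\CN)\xrightarrow{\ \mu\ }\Psi_{\chi_2}(\uV)^* .
\end{align*}
The isomorphism in the second line comes from Proposition \ref{admissible}(1) and the compact case of Theorem \ref{main}(1), which allows $\CN$ to be unbounded. By Theorem \ref{main}(2) and the properties of \eqref{functoriality}:
\begin{itemize}
\item $\tau_\uV$ is natural in $\uV$ and $\Pi^n$-equivariant;
\item $\tau_{(V,W)}=\tau_{V\otimes W}$;
\item $\tau_\BC=\mu(u)=1$, since $\Phi(1_\CM)=1_\CN$ and $1_\CN\circ u=u\circ1_{\CM'}$.
\end{itemize}

The maps $\tau_{V^*}:V\to V$ form an endomorphism of the standard fiber functor, that is, a linear functional $\tau$ on the ring of functions $\BC[\cG]$. We have $\tau(1)=1$. By the first two properties, its action on $V\otimes W$ intertwines $\rho_1(\gamma)\otimes1$ with $\rho_2(\gamma)\otimes1$ for every $\gamma\in\Pi$. In terms of matrix coefficients, this says that $\tau$ kills all functions of the form
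$$g\mapsto\Bigl(\varphi\bigl(g\rho_1(\gamma)\bigr)-\varphi\bigl(\rho_2(\gamma)g\bigr)\Bigr)\cdot\varphi'(g),\qquad\varphi,\varphi'\in\BC[\cG].$$
These functions span an ideal, which is proper because $\tau(1)=1$. By the Nullstellensatz they have a common zero $g\in\cG(\BC)$. Then $g\rho_1(\gamma)=\rho_2(\gamma)g$ for all $\gamma$. \qed

\section{Appendix: proof of Proposition \ref{admissible}}\label{app}

In this section connections are written in terms of $\theta=z\partial_z$.

\ssec{Finite determinacy}
Point (1) is a version with parameters of a classical statement, cf.\ \cite{BV}. Let $\nabla_0$ be the connection $\chi$, and $D$ the induced connection on $L=\cg\pparz$. Put $L_0=\cg[[z]]$. We claim that there are integers $m_1>b\ge0$ with
\begin{equation}\label{surj}
z^mL_0\subset D(z^{m-b}L_0)\quad\text{for all }m\ge m_1 .
\end{equation}

Since $L$ is solvable, the operator $h$ of Lemma \ref{Poincare} gives a right inverse $h_L$ of $D$ on $L\otimes\CE_\BC$. By \eqref{estimate}, $h_L(z^mL_0)\subset z^mL'$ for all $m\ge0$, where $L'$ is a finitely generated $\BC[[z]]$-submodule. We may enlarge $L'$ so that it is $\Pi$-stable. The horizontal sections form a finite-dimensional space, so for $m\gg0$ none of them except $0$ lies in $z^mL'$. For $B\in z^mL_0$ and $\gamma\in\Pi$, the element $\gamma h_L(B)-h_L(B)$ is horizontal and lies in $z^mL'$, so it vanishes. Thus $h_L(B)\in z^m(L\cap L')$, which proves \eqref{surj}.

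Solving termwise, we see that \eqref{surj} remains true with coefficients in any commutative algebra $R$. Let $B\in z^m\cg\otimes R[[z]]$ with $m\ge m_1$, and choose $\xi\in z^{m-b}\cg\otimes R[[z]]$ with $D\xi=B$. Then
$$e^\xi(\nabla_0+B)e^{-\xi}=\nabla_0+B',\qquad
B'=\sum_{r\ge1}\Bigl(\frac1{r!}-\frac1{(r+1)!}\Bigr)(\on{ad}\xi)^rB .$$
The order of $B'$ is at least $2m-b>m$. Iterating, we obtain a convergent product in $\cG(R[[z]])$ that conjugates $\nabla_0+B$ to $\nabla_0$. This proves (1), for any $m_0\ge m_1$.

\ssec{Nilpotent thickenings}\label{thick}
Let $\fn\subset R$ be a nilpotent ideal, and $L$ a connection over $R\pparz$ whose reduction modulo $\fn$ is solvable. We show that $L$ is solvable.

We may assume that $\fn^2=0$. The kernel of $\CE_R\to\CE_{R/\fn}$ is the square-zero ideal $\CE_\fn$. Lift the module of solutions to a finitely generated projective $R$-module $\Psi$. Lift the trivialization to an $\CE_R$-linear map $g:\Psi\otimes_R\CE_R\to L\otimes\CE_R$, which is automatically an isomorphism. It transforms the connection into $\theta+B$ with $B\in\CE_{\End(\Psi)\otimes_R\fn}$. By Lemma \ref{Poincare}, $B=\theta(\eta)$ for some $\eta$ in the same space. Then $g\circ(1-\eta)$ is horizontal, as required.

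To prove (2), let $\CM$ be finitely generated. The center acts on it through some $\fZ_k$, and we may assume that $\chi$ factors through $\fZ_k$. The ideal in (1) is finitely generated and contained in $\ker\chi$, so some power of it kills $\CM$. By (1) and the above, the quotient of $\fZ_k$ by this power is admissible. Finally, an irreducible module has countable dimension over $\BC$, and so has a central character by Schur's lemma.

\ssec{Regular singularities}\label{regular}
Let $L$ be a connection over $R\pparz$ with a free $R[[z]]$-lattice $L_0$ stable under $\theta$. Suppose that $\theta$ acts on $L_0/zL_0$ by an operator annihilated by a non-zero polynomial with complex coefficients. We show that $L$ is solvable.

Each $z^{-k}L_0/z^kL_0$ is the direct sum of the generalized eigenspaces of $\theta$, and these are projective over $R$. For fixed $c\in\BC$, only finitely many of the quotients $z^mL_0/z^{m+1}L_0$ have $c$ as an eigenvalue. So the $c$-eigenspaces stabilize to a finitely generated projective submodule $L^c\subset L$, on which $\theta-c$ is nilpotent. Multiplication by $z$ identifies $L^c$ with $L^{c+1}$. Hence
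$$L=\bigoplus_cL^c\otimes_RR\pparz,$$
where $c$ runs over a finite set of representatives of the eigenvalues modulo $\BZ$. The horizontal sections $z^{-c}\exp\bigl(-\ell\,(\theta-c)|_{L^c}\bigr)w$, for $w\in L^c$, give the required trivialization.

A highest weight module is a quotient of $\BV_1$. The central elements $v_{a,-d_a-1}$ have degree zero, so they act on it by scalars $c_a$. Let $R=\fZ_1/(v_{a,-d_a-1}-c_a)$, and let $V=\bigoplus_{r\in\frac12\BZ}V(r)$ be the principal grading. The lattice
$$L_0=\bigoplus_rz^{-\lfloor r\rfloor}V(r)\otimes R[[z]]$$
is stable under $z\nabla$, which acts on $L_0/zL_0$ by a complex matrix. Thus $R$ is admissible.

To prove (3), let $\CM$ be finitely generated, with a locally finite action of $\Lie(I)$. By Lie's theorem it has a finite filtration whose subquotients are highest weight modules. So, for some $k$, the center acts on $\CM$ through the quotient of $\fZ_k$ by a finite product of ideals of the kind just considered. Any two of these ideals are equal or comaximal. The quotient is therefore a finitely presented nilpotent thickening of a finite product of admissible rings. It is admissible by Sect.~\ref{thick}. \qed

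\end{document}
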